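\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\restatedname}{}
\newtheorem*{restatedinner}{\restatedname}
\newenvironment{restated}[1]
  {\renewcommand{\restatedname}{Theorem~\ref{#1}}\begin{restatedinner}}
  {\end{restatedinner}}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\HP}{\mathbb{H}P}
\newcommand{\OP}{\mathbb{O}P}
\newcommand{\LP}{\mathcal{L}}
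\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ph}{ph}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\denom}{denom}

\title{Smooth manifolds with nonzero signature and few critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  By a theorem of Eells and Kuiper, a Morse function with three
  critical points forces the dimension of a closed manifold to be at
  most $16$. How large can the dimension be for an arbitrary odd
  number of critical points?

  We answer this question for orientable smooth manifolds, up to a
  constant factor. More generally, a closed oriented smooth manifold
  with nonzero signature has dimension less than $27$ times the sum of
  its mod $2$ Betti numbers. No assumption is made on the connectivity,
  on the torsion, or on the existence of a Spin structure. The reason
  is that gaps in the mod $p$ cohomology force all Pontryagin numbers
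  to be divisible by a large power of $p$. We also show that the
  positive dimensions in which five critical points occur, with or
  without an orientation, are exactly $2$, $4$, $8$ and $16$.

  The appendix collects the estimates on $p$-adic valuations which
  enter the proofs.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:introduction}

Fix an integer $k\geq 2$. We consider the question of which dimensions
$n>0$ contain a closed smooth manifold $M^n$ carrying a Morse function
with exactly $k$ critical points. For $k$ even, the spheres give
examples in every dimension. For $k$ odd, the Euler characteristic of
$M$ is odd, and if $M$ is oriented, then $n$ is divisible by $4$ and the
signature $\sigma(M)$ is odd. By the Morse inequalities, we are led to a
realization problem: how small can the cohomology of a closed smooth
$n$-manifold with nonzero signature be?

The case $k=3$ was treated by Eells and Kuiper \cite{EK}, and only the
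dimensions $2$, $4$, $8$ and $16$ occur. This restriction is an instance
of the Hopf invariant one theorem (\cite{Adams}, \cite{AA}). For
$(2m-1)$-connected $4m$-manifolds, the possible signatures and
Pontryagin numbers were determined by Krannich and Reinhold \cite{KR}.
Rational cohomology alone is much less restrictive. There are closed
smooth manifolds with total rational Betti number three in dimensions
$32$, $128$ and $256$ (\cite{Su}, \cite{KS}), although none of them is
Spin (\cite{FS}, \cite{KS}). The corresponding question for almost
complex manifolds with total Betti number three was studied in
\cite{AM} and \cite{Hu}. All of these results concern cohomology
concentrated in three degrees, and we are not aware of a published bound
on the dimension for general $k$.

\subsection*{Main results}

All manifolds have positive dimension. For a prime $p$, let $\nu_p$
denote the $p$-adic valuation on $\Q$, with $\nu_p(0)=\infty$. We write
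\[
  b(M)=\sum_i\dim H^i(M;\F_2),\qquad
  d_p(M)=\#\{\,i : H^i(M;\F_p)\neq 0\,\}.
\]

In Section~\ref{section:signature}, by estimating each term of the
signature formula $2$-adically, we obtain a linear bound on the
dimension.

\begin{maintheorem}\label{main:signature}
  Let $M$ be a closed oriented smooth $n$-manifold with
  $\sigma(M)\neq0$. Then
  \[
    n<27\,\bigl(d_2(M)-1\bigr)+3\,\nu_2(\sigma(M))\leq 27\,\bigl(b(M)-1\bigr).
  \]
  In particular, if a closed orientable smooth $n$-manifold has a Morse
  function with an odd number $k$ of critical points, then $n<27(k-1)$.
\end{maintheorem}

The order of growth is the correct one, since $\HP^{k-1}$ has dimension
$4(k-1)$ and a Morse function with $k$ critical points. We do not
determine the best constant, which therefore lies between $4$ and $27$.
The examples of dimension $128$ and $256$ above show that the inequality
is false for rational Betti numbers. It is also false for topological
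manifolds: the Milnor $E_8$ manifolds have $\sigma=8$ and $b=10$ in
arbitrarily high dimensions.

In Section~\ref{section:pontryagin}, we apply the same estimate to every
Pontryagin number and at every prime.

\begin{maintheorem}\label{main:pontryagin}
  Let $M$ be a closed oriented smooth manifold of dimension $n=4m$. For
  every prime $p$, every integer $h\geq0$ and every partition $I$ of
  $m$,
  \[
    \nu_p\bigl(p_I[M]\bigr)\geq
    \frac{n}{2(p-1)}\Bigl(1-\frac{3}{p^h}\Bigr)-(2h+6)\bigl(d_p(M)-1\bigr).
  \]
\end{maintheorem}

For fixed $p$ and $d_p(M)=o(n)$, this gives the lower bound
$(1-o(1))\,n/(2p-2)$, which is asymptotically sharp
(Example~\ref{example:sharp}).

The proof of Theorem~\ref{main:signature} needs an orientation. In
Section~\ref{section:five}, we settle the first case after that of Eells
and Kuiper exactly, including nonorientable manifolds.

\begin{maintheorem}\label{main:five}
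  There is a closed smooth $n$-manifold with a Morse function having
  exactly five critical points if and only if $n\in\{2,4,8,16\}$.
\end{maintheorem}

The estimate behind Theorems~\ref{main:signature}
and~\ref{main:pontryagin} is proved in
Sections~\ref{section:fundamental-class} and~\ref{section:denominators}.
The use of the eigenvalues of Adams operations to control the Chern
character of a torsion-free space goes back to Adams and Atiyah
\cite{AA} and to Hubbuck \cite{Hubbuck}. The orders of the differentials
in the Atiyah--Hirzebruch spectral sequence were studied by Buchstaber
\cite{Buchstaber}. Bounding the terms of the signature formula by their
$2$-adic valuations is the method of Fowler and Su \cite{FS} and of
Kennard and Su \cite{KS} for rational projective planes. What gives a
linear bound here is that the denominators can be charged to the
individual degrees in which $M$ has cohomology, torsion included, and
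that each degree is charged at most twice, however many factors the
characteristic number has.

\section{The fundamental class in $K$-homology}
\label{section:fundamental-class}

Until the end of Section~\ref{section:pontryagin}, $M$ is a closed
oriented smooth manifold of dimension $n=4m$. We fix a prime $p$ and
write $\nu=\nu_p$. Let $\ell=3$ if $p=2$, and let $\ell>1$ be a primitive
root modulo $p^2$ if $p$ is odd. We record the rational cohomology and
the torsion of $M$ in the two sets
\begin{align*}
  S&=\{\,j : 0<j<m,\ H^{4j}(M;\Q)\neq0\,\},\\
  T&=\{\,i : 0<i<2m,\ H^{2i+1}(M;\Z)\text{ has an element of order }p\,\},
\end{align*}
and put $s=|S|$ and $t=|T|$. The mod $p$ cohomology of $M$ is nonzero in
the degrees $0$ and $n$, in degree $4j$ for $j\in S$, and in degree
$2i+1$ for $i\in T$. These degrees are distinct, so
\begin{equation}\label{eq:count}
  s+t+1\leq d_p(M)-1.
\end{equation}

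Let $K$ be the periodic complex $K$-theory spectrum localized at $p$. We
use the following standard facts (see \cite{AdamsBook}). Since $\ell$ is
prime to $p$, the Adams operation is a map of spectra
$\psi^\ell\colon K\to K$, and it acts on $\pi_{2i}K\cong\Z_{(p)}$ as
multiplication by $\ell^i$. The Chern character identifies
$K_*(M)\otimes\Q$ with $H_*(M;\Q)\otimes\pi_*K$, naturally and compatibly
with cap products. A class $\zeta\in K_n(M)$ thus has components
\begin{equation}\label{eq:chern-character}
  \ch_i\zeta\in H_{n-2i}(M;\Q),\qquad
  \ch_i(\psi^\ell\zeta)=\ell^i\ch_i\zeta .
\end{equation}

An oriented manifold need not have a fundamental class in $K$-homology.
However, a multiple of $[M]$ does lift, and the multiple can be chosen to
depend only on $T$.

\begin{proposition}\label{proposition:lift}
  Let $N=\prod_{i\in T}(\ell^i-1)$. There is a class $\zeta\in K_n(M)$
  with $\ch_0\zeta=N[M]$.
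\end{proposition}

\begin{proof}
  Consider the Atiyah--Hirzebruch spectral sequence
  \[
    E^2_{u,v}=H_u(M;\pi_vK)\Longrightarrow K_{u+v}(M).
  \]
  The odd rows vanish, so the only possible differentials are
  \[
    d^{2i+1}\colon E^{2i+1}_{u,2e}\to E^{2i+1}_{u-2i-1,\,2e+2i},\qquad i\geq1 .
  \]
  The operation $\psi^\ell$ commutes with $d^{2i+1}$. It acts by $\ell^e$
  on the source and by $\ell^{e+i}$ on the target. As $\ell$ is a unit in
  $\Z_{(p)}$, we get
  \begin{equation}\label{eq:differential}
    (\ell^i-1)\,d^{2i+1}=0.
  \end{equation}

  Write $E^r_{u,v}=Z^r/B^r$ with $B^r\subset Z^r\subset E^2_{u,v}$. By
  Equation~\eqref{eq:differential}, each $B^{r+1}/B^r$ is a torsion
  group, and so each $B^r$ is a torsion group by induction. Hence, if
  $E^2_{u,v}$ is torsion-free, all differentials arriving at the position
  $(u,v)$ are zero. By Poincar\'e duality,
  $H_{n-2i-1}(M;\Z)\cong H^{2i+1}(M;\Z)$. Therefore the differential
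  $d^{2i+1}$ leaving the position $(n,0)$ is zero for $i\notin T$, and it
  is killed by $\ell^i-1$ for $i\in T$.

  It follows that $N[M]$ lies in $E^\infty_{n,0}\subset H_n(M;\Z_{(p)})$.
  Since $M$ has dimension $n$, the group $E^\infty_{n,0}$ is the top
  quotient of $K_n(M)$, and the quotient map is $\ch_0$.
\end{proof}

\begin{remark}\label{remark:spinc}
  A Spin$^c$ manifold has a fundamental class in $K$-homology
  \cite{ABS}, so we may then take $N=1$. For such a manifold, all the
  estimates below hold with $T$ replaced by the empty set.
\end{remark}

\section{Denominators of the Pontryagin character}
\label{section:denominators}

Write the total Pontryagin class of $M$ formally as $\prod_i(1+x_i^2)$.
The Pontryagin character of the tangent bundle is
\[
  \ch(\tau_M\otimes\C)=n+\sum_{j\geq1}\ph_j,\qquad
  \ph_j=\frac{2}{(2j)!}\sum_i x_i^{2j}\in H^{4j}(M;\Q).
\]
A \textbf{composition} of $m$ is an ordered sequence $J=(j_1,\ldots,j_r)$
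of positive integers with sum $m$. Its partial sums are $a_0=0$ and
$a_e=j_1+\cdots+j_e$. We put
\[
  \ph_J[M]=\langle\ph_{j_1}\cdots\ph_{j_r},[M]\rangle\in\Q .
\]

\begin{proposition}\label{proposition:denominator}
  For every composition $J=(j_1,\ldots,j_r)$ of $m$,
  \[
    \nu\bigl(\ph_J[M]\bigr)\geq-\sum_{i\in T}\bigl(2+\nu(i)\bigr)
    -\sum_{e=1}^r\ \sum_{\substack{c\in S\\ a_{e-1}<c<a_e}}
    \bigl(6+\nu(c-a_{e-1})+\nu(a_e-c)\bigr).
  \]
\end{proposition}

\begin{proof}
  Let $H=\bigoplus_{j=0}^mH^{4j}(M;\Q)$, and say that the $j$-th summand
  has \textbf{weight} $j$. Let $q=\ell^2$, and let $\Psi\colon H\to H$ be
  multiplication by $q^j$ in weight $j$. For $\zeta\in K_n(M)$, let
  $\theta(\zeta)\in H$ be the Poincar\'e dual of $\sum_j\ch_{2j}\zeta$.
  The image $\Lambda$ of $\theta$ is a $\Z_{(p)}$-submodule of $H$ with
  the following properties.
  \begin{enumerate}[(i)]
  \item $\Psi\Lambda\subset\Lambda$. This follows from
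    Equation~\eqref{eq:chern-character}.
  \item $\Lambda$ is closed under multiplication by $\sum_{j\geq1}\ph_j$.
    Indeed, this class is the Chern character of $E=\tau_M\otimes\C-n$.
    It lies in degrees divisible by $4$, so
    $\theta(E\frown\zeta)=\ch(E)\,\theta(\zeta)$.
  \item $\langle\lambda,[M]\rangle\in\Z_{(p)}$ for all
    $\lambda\in\Lambda$. Indeed, $\langle\theta(\zeta),[M]\rangle$ is the
    image of $\zeta$ in $K_n(\mathrm{pt})\cong\Z_{(p)}$.
  \item $\Lambda$ contains an element whose component of weight $0$ is
    $N$. This is Proposition~\ref{proposition:lift}.
  \end{enumerate}

  Call $x\in H^{4a}(M;\Q)$ a \textbf{leading term} if $\Lambda$ contains
  an element of the form $x+(\text{terms of weight}>a)$. The following
  lemma shows that the cost of multiplying a leading term by a single
  $\ph_j$ depends only on the weights which are jumped over.

  \begin{lemma}\label{lemma:jump}
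    Let $0\leq a<a'\leq m$, and put
    \[
      D(a,a')=\prod_{\substack{c\in S\\ a<c<a'}}(q^a-q^c)(q^{a'}-q^c).
    \]
    If $x$ is a leading term of weight $a$, then $D(a,a')\,\ph_{a'-a}\,x$
    is a leading term of weight $a'$.
  \end{lemma}

  \begin{proof}
    Let $P(z)=\prod(z-q^c)$, the product being over the $c\in S$ with
    $a<c<a'$. By (i), the operator $P(\Psi)$ preserves $\Lambda$. It
    annihilates every weight strictly between $a$ and $a'$, because those
    summands which are not indexed by $S$ are zero.

    Start with $x+(\text{weight}>a)\in\Lambda$. Applying $P(\Psi)$ gives
    \[
      P(q^a)\,x+(\text{weight}\geq a')\in\Lambda .
    \]
    Next we multiply by $\sum_{j\geq1}\ph_j$, which has no component of
    weight $0$. By (ii),
    \[
      P(q^a)\sum_{j=1}^{a'-a}\ph_j\,x+(\text{weight}>a')\in\Lambda .
    \]
    A second application of $P(\Psi)$ removes the summands with
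    $j<a'-a$, and leaves
    \[
      P(q^a)P(q^{a'})\,\ph_{a'-a}\,x+(\text{weight}>a')\in\Lambda .
    \]
    Since $P(q^a)P(q^{a'})=D(a,a')$, this is the claim.
  \end{proof}

  We can now prove Proposition~\ref{proposition:denominator}. By (iv),
  $N$ is a leading term of weight $0$. Applying Lemma~\ref{lemma:jump} to
  the intervals $(a_0,a_1),\ldots,(a_{r-1},a_r)$ in turn produces a
  leading term of weight $m$, that is, an element of $\Lambda$. By (iii),
  \[
    N\cdot\prod_{e=1}^rD(a_{e-1},a_e)\cdot\ph_J[M]\in\Z_{(p)} .
  \]
  By Lemma~\ref{lemma:order}, we have $\nu(\ell^i-1)\leq2+\nu(i)$, and
  $\nu(q^u-q^v)\leq3+\nu(u-v)$ for $u\neq v$. Taking valuations gives the
  stated inequality.
\end{proof}

Each element of $S$ occurs in at most one of the inner sums in
Proposition~\ref{proposition:denominator}. This leads to a bound which
depends only on the sizes of $S$ and $T$.

\begin{corollary}\label{corollary:denominator}
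  For every composition $J=(j_1,\ldots,j_r)$ of $m$ and all integers
  $g,h\geq0$,
  \[
    \nu\bigl(\ph_J[M]\bigr)\geq-(g+2)\,t-(2h+6)(s+1-r)
    -\frac{2m}{p-1}\Bigl(\frac1{p^g}+\frac1{p^h}\Bigr).
  \]
\end{corollary}

\begin{proof}
  We may assume that $\ph_J[M]\neq0$. Then each partial product
  $\ph_{j_1}\cdots\ph_{j_e}$ is nonzero, so $a_1,\ldots,a_{r-1}$ belong
  to $S$. If $s_e$ is the number of elements of $S$ strictly between
  $a_{e-1}$ and $a_e$, it follows that $\sum_es_e=s+1-r$.

  For fixed $e$, the numbers $c-a_{e-1}$ are $s_e$ distinct integers in
  $[1,j_e]$, and so are the numbers $a_e-c$. By
  Lemma~\ref{lemma:distinct}, the $e$-th inner sum in
  Proposition~\ref{proposition:denominator} is at most
  \[
    (2h+6)\,s_e+\frac{2j_e}{p^h(p-1)} .
  \]
  By the same lemma, the sum over $T\subset[1,2m]$ is at most
  \[
    (g+2)\,t+\frac{2m}{p^g(p-1)} .
  \]
  Adding these bounds and using $\sum_ej_e=m$ proves the corollary.
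\end{proof}

\section{Manifolds with nonzero signature}
\label{section:signature}

In this section $p=2$. The logarithm of the characteristic power series
of the $\LP$-genus is
\[
  \log\frac{x}{\tanh x}
  =\sum_{j\geq1}\frac{2^{2j}(2^{2j-1}-1)B_{2j}}{j\,(2j)!}\,x^{2j}
  =\frac{x^2}{3}-\frac{7x^4}{90}+\cdots ,
\]
where $B_{2j}$ is a Bernoulli number. The total $\LP$-class of $M$ is
therefore $\exp\bigl(\sum_j\gamma_j\ph_j\bigr)$, with
\[
  \gamma_j=\frac{2^{2j-1}(2^{2j-1}-1)B_{2j}}{j}.
\]
The Hirzebruch signature theorem takes the form
\begin{equation}\label{eq:signature}
  \sigma(M)=\sum_{J=(j_1,\ldots,j_r)}
  \frac{\gamma_{j_1}\cdots\gamma_{j_r}}{r!}\,\ph_J[M],
\end{equation}
where $J$ runs over the compositions of $m$. By the von Staudt--Clausen
theorem, $\nu_2(B_{2j})=-1$, and hence
\begin{equation}\label{eq:gamma}
  \nu_2(\gamma_j)=2j-2-\nu_2(j).
\end{equation}
This is equivalent to the computation in \cite{FS} of the $2$-adic
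valuation of the coefficient of $p_j$ in $\LP_j$.

\begin{restated}{main:signature}
  Let $M$ be a closed oriented smooth $n$-manifold with
  $\sigma(M)\neq0$. Then
  \[
    n<27\,\bigl(d_2(M)-1\bigr)+3\,\nu_2(\sigma(M))\leq 27\,\bigl(b(M)-1\bigr).
  \]
  In particular, if a closed orientable smooth $n$-manifold has a Morse
  function with an odd number $k$ of critical points, then $n<27(k-1)$.
\end{restated}

\begin{proof}
  Since the signature is nonzero, $n=4m$. Fix a composition
  $J=(j_1,\ldots,j_r)$ of $m$. Lemma~\ref{lemma:distinct}, applied to a
  single integer, gives $\nu_2(j)\leq7+j/128$. We also have
  $\nu_2(r!)\leq r$. By Equation~\eqref{eq:gamma},
  \[
    \nu_2\Bigl(\frac{\gamma_{j_1}\cdots\gamma_{j_r}}{r!}\Bigr)
    \geq2m-\frac{m}{128}-10r .
  \]
  Corollary~\ref{corollary:denominator} with $g=8$ and $h=2$ gives
  \[
    \nu_2\bigl(\ph_J[M]\bigr)\geq-10t-10(s+1-r)-\frac{m}{128}-\frac m2 .
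  \]
  When we add these inequalities, $r$ cancels. Every term of
  Equation~\eqref{eq:signature} thus satisfies the same lower bound, and
  so does their sum:
  \begin{equation}\label{eq:signature-bound}
    \nu_2(\sigma(M))\geq\frac{95}{256}\,n-10\,(s+t+1).
  \end{equation}
  Now $2560/95<27$ and $256/95<3$, so the first inequality of the theorem
  follows from \eqref{eq:count}.

  The middle Betti number of $M$ is at least $|\sigma(M)|$. Therefore
  \[
    b(M)\geq d_2(M)+|\sigma(M)|-1\geq d_2(M)+\nu_2(\sigma(M)),
  \]
  which gives the second inequality.

  Finally, suppose that a closed oriented manifold $M$ has a Morse
  function with an odd number $k$ of critical points. Then its Euler
  characteristic is odd. By Poincar\'e duality, its dimension is
  divisible by $4$ and its signature is odd. The Morse inequalities give
  $b(M)\leq k$, so $n<27(k-1)$.
\end{proof}

The first inequality does not involve the size of the cohomology groups.
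It therefore restricts Morse functions with arbitrarily many critical
points.

\begin{corollary}
  On a closed orientable smooth $n$-manifold with odd Euler
  characteristic, every Morse function has critical points of more than
  $1+n/27$ different indices.
\end{corollary}

By Remark~\ref{remark:spinc}, inequality~\eqref{eq:signature-bound} holds
with $t=0$ for a Spin$^c$ manifold, so in that case
Theorem~\ref{main:signature} is also true with rational coefficients. In
general, a manifold with nonzero signature and little rational cohomology
must have $2$-torsion in many degrees. We make this explicit for the
rational projective planes of \cite{Su} and \cite{KS}.

\begin{proposition}\label{proposition:planes}
  Let $M$ be a closed oriented smooth manifold of dimension $n$ divisible
  by $8$, with $H^*(M;\Q)\cong\Q[x]/\langle x^3\rangle$. Then $H^*(M;\Z)$
  has $2$-torsion in at least
  \[
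    \frac{3n}{32}-\frac{3}{4}\,\nu_2(n)
  \]
  different odd degrees.
\end{proposition}

\begin{proof}
  Here $S=\{m/2\}$, and only the compositions $(m)$ and $(m/2,m/2)$
  contribute to Equation~\eqref{eq:signature}. Put
  $W=\sum_{i\in T}(2+\nu_2(i))$. By
  Proposition~\ref{proposition:denominator} and
  Equation~\eqref{eq:gamma}, these two terms have valuations at least
  \[
    2m-6-3\nu_2(m)-W\qquad\text{and}\qquad 2m-3-2\nu_2(m)-W,
  \]
  respectively. Their sum is $\sigma(M)=\pm1$, so
  $W\geq n/2-3\nu_2(n)$. On the other hand, Lemma~\ref{lemma:distinct}
  with $h=2$ gives $W\leq4t+n/8$. Comparing the two bounds proves the
  proposition.
\end{proof}

For instance, there is $2$-torsion in at least $7$ odd degrees when
$n=128$, and in at least $18$ odd degrees when $n=256$.

\section{Divisibility of Pontryagin numbers}
\label{section:pontryagin}

We return to an arbitrary prime $p$. By Newton's identities, the total
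Pontryagin class is
\begin{equation}\label{eq:newton}
  1+p_1+p_2+\cdots=\exp\Bigl(\sum_{j\geq1}(-1)^{j-1}(2j-1)!\,\ph_j\Bigr).
\end{equation}
The factorials now take over the role of the coefficients $\gamma_j$.

\begin{restated}{main:pontryagin}
  Let $M$ be a closed oriented smooth manifold of dimension $n=4m$. For
  every prime $p$, every integer $h\geq0$ and every partition $I$ of
  $m$,
  \[
    \nu_p\bigl(p_I[M]\bigr)\geq
    \frac{n}{2(p-1)}\Bigl(1-\frac{3}{p^h}\Bigr)-(2h+6)\bigl(d_p(M)-1\bigr).
  \]
\end{restated}

\begin{proof}
  Expand each factor of $p_I$ by Equation~\eqref{eq:newton}. Since
  multinomial coefficients are integers, $p_I[M]$ is an integral linear
  combination of the numbers
  \[
    C_J\cdot\ph_J[M],\qquad C_J=\frac{(2j_1-1)!\cdots(2j_r-1)!}{r!},
  \]
  where $J=(j_1,\ldots,j_r)$ is a composition of $m$. By
  Lemma~\ref{lemma:factorial} and the inequality $\nu_p(r!)\leq r$,
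  \[
    \nu_p(C_J)\geq\frac{2m}{p-1}\Bigl(1-\frac1{p^h}\Bigr)-(h+2)\,r .
  \]
  We add the bound of Corollary~\ref{corollary:denominator} with $g=h$.
  As $h+2\leq2h+6$, we obtain
  \[
    \nu_p\bigl(C_J\cdot\ph_J[M]\bigr)\geq
    \frac{2m}{p-1}\Bigl(1-\frac3{p^h}\Bigr)-(2h+6)(s+t+1).
  \]
  The theorem follows from \eqref{eq:count}.
\end{proof}

With $p=2$ and $h=4$, the lower bound is $13n/32-14(d_2(M)-1)$. This has
the following consequence.

\begin{corollary}
  If a closed oriented smooth $n$-manifold $M$ has an odd Pontryagin
  number, then $n<35\,(d_2(M)-1)$.
\end{corollary}

\begin{example}\label{example:sharp}
  By Milnor and Kervaire \cite{MK}, there is a closed almost
  parallelizable smooth $4m$-manifold $M$ with
  \[
    p_m[M]=\pm\epsilon_m\,(2m-1)!\,\denom(B_{2m}/4m),
  \]
  where $\epsilon_m$ is $1$ for $m$ even and $2$ for $m$ odd. For
  $m\geq2$, surgery below the middle dimension makes $M$
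  $(2m-1)$-connected, so that $d_p(M)=3$. For fixed $p$, Legendre's
  formula and the von Staudt--Clausen theorem give
  \[
    \nu_p\bigl(p_m[M]\bigr)=\frac{n}{2(p-1)}+O(\log n).
  \]
  Theorem~\ref{main:pontryagin} with $h=\lceil\log_pn\rceil$ gives the
  lower bound $n/(2p-2)-O(\log n)$ whenever $d_p(M)$ is bounded. So the
  main term cannot be improved.
\end{example}

\section{Morse functions with five critical points}
\label{section:five}

For five critical points, the cohomology ring is small enough to be
examined directly. We need the following consequence of Adams'
factorization of Steenrod squares through secondary operations.

\begin{theorem}[Adams \cite{Adams}]\label{theorem:adams}
  Let $\mu=2^{r+1}$ with $r\geq3$, and let $u\in H^e(X;\F_2)$ satisfy
  $\Sq^cu=0$ for $0<c<\mu$. Then $\Sq^\mu u$ is a sum of Steenrod
  operations of positive degree applied to classes in the groups
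  $H^{e+2^i+2^j-1}(X;\F_2)$, where $0\leq i\leq j\leq r$.
\end{theorem}

We also use Adem's theorem that $\Sq^\mu$ is decomposable unless $\mu$ is
a power of $2$. One family of cases has to be excluded by $K$-theory, and
we deal with it first.

\begin{lemma}\label{lemma:equally-spaced}
  Let $a\geq8$ be a power of $2$. There is no closed $4a$-manifold $M$
  such that $H^*(M;\F_2)$ is one-dimensional in the degrees
  $0,a,2a,3a,4a$ and zero in all other degrees.
\end{lemma}

\begin{proof}
  Such a manifold is orientable, and its integral cohomology has no
  $2$-torsion. By Poincar\'e duality, we can choose generators
  $y,x,z,\omega$ of $H^*(M;\Z)$ modulo torsion in the degrees
  $a,2a,3a,4a$ such that
  \[
    x^2=yz=\omega,\qquad y^2=hx,\qquad xy=hz
  \]
  for some integer $h$. The group $\widetilde K^0(M)\otimes\Z_{(2)}$ is
  free, with a basis $Y,X,Z,\Omega$ whose Chern characters have the form
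  \begin{align*}
    \ch Y&=y+\alpha x+\beta z+\beta'\omega, &
    \ch X&=x+\delta z+\varepsilon\omega,\\
    \ch Z&=z+\varphi\omega, &
    \ch\Omega&=\omega,
  \end{align*}
  with rational coefficients. Put $g=a/2=2^i$, so that $i\geq2$. The
  Adams operations are then
  \begin{align*}
    \psi^eZ&=e^{3g}Z+\varphi(e^{4g}-e^{3g})\,\Omega,\\
    \psi^eX&=e^{2g}X+\delta(e^{3g}-e^{2g})\,Z+U_e\,\Omega,\\
    \psi^eY&\equiv e^{g}Y+\alpha(e^{2g}-e^{g})\,X+V_e\,Z\pmod{\Omega},
  \end{align*}
  where
  \[
    U_e=(e^{4g}-e^{2g})\Bigl(\varepsilon-\frac{\delta\varphi}{e^g+1}\Bigr),
    \qquad
    V_e=(e^{3g}-e^{g})\Bigl(\beta-\frac{\alpha\delta}{e^g+1}\Bigr).
  \]
  All coefficients in the formulas for $\psi^e$ lie in $\Z_{(2)}$. Since
  $\nu_2(3^g-1)=i+2$, the case $e=3$ shows that
  \begin{equation}\label{eq:delta-phi}
    \nu_2(\delta)\geq-(i+2),\qquad\nu_2(\varphi)\geq-(i+2).
  \end{equation}
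  Let $\kappa=(3^g+1)^{-1}-(2^g+1)^{-1}$, which has $\nu_2(\kappa)=-1$.
  Eliminating $\varepsilon$ and $\beta$ between $e=2$ and $e=3$ gives
  \begin{align}
    \kappa\,\delta\varphi
      &=\frac{U_2}{2^{4g}-2^{2g}}-\frac{U_3}{3^{4g}-3^{2g}},\label{eq:upper}\\
    \kappa\,\alpha\delta
      &=\frac{V_2}{2^{3g}-2^{g}}-\frac{V_3}{3^{3g}-3^{g}}.\label{eq:lower}
  \end{align}

  We have $\psi^2X\equiv X^2=\Omega$ modulo $2$, so $U_2$ is odd. The
  first fraction in Equation~\eqref{eq:upper} therefore has valuation
  $-2g$, while the second has valuation at least $-(i+3)>-2g$. Hence
  $\nu_2(\delta\varphi)=1-2g$. Together with \eqref{eq:delta-phi}, this
  gives $2^{i+1}-1\leq2i+4$, so $i=2$ and $g=4$. Then
  $\nu_2(\delta\varphi)=-7$ and $\nu_2(\varphi)\geq-4$, so
  \[
    \nu_2(\delta)\leq-3 .
  \]
  With $g=4$, Equation~\eqref{eq:lower} gives
  $\nu_2(\alpha\delta)\geq-4$, and so $\nu_2(\alpha)\geq-1$.

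  Finally, we use the ring structure. Comparing Chern characters, we find
  \[
    Y^2\equiv hX+h(2\alpha-\delta)\,Z\pmod\Omega,\qquad
    XY=hZ+(\alpha+\delta-h\varphi)\,\Omega .
  \]
  The first identity forces $\nu_2(h)\geq3$. Then $\alpha$ and $h\varphi$
  both have valuation at least $-1$, whereas $\nu_2(\delta)\leq-3$. So
  the coefficient of $\Omega$ in $XY$ is not in $\Z_{(2)}$, which is a
  contradiction.
\end{proof}

\begin{restated}{main:five}
  There is a closed smooth $n$-manifold with a Morse function having
  exactly five critical points if and only if $n\in\{2,4,8,16\}$.
\end{restated}

\begin{proof}
  For existence, add a cancelling pair of critical points to the standard
  Morse function on $\RP^2$, $\CP^2$, $\HP^2$ or $\OP^2$.

  Conversely, after passing to a component, we have a connected closed
  manifold $M$ with odd Euler characteristic and $b(M)\leq5$. All
  cohomology in this proof has coefficients in $\F_2$. By Poincar\'e
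  duality, $n=2\mu$ and $H^\mu(M)$ has odd dimension, so there is a class
  $x\in H^\mu(M)$ with $\Sq^\mu x=x^2\neq0$. If $M$ has no cohomology
  strictly between the degrees $\mu$ and $n$, then $\mu\in\{1,2,4,8\}$ by
  the theorems of Adem and Adams.

  Otherwise $\mu=a+c$ for some $a,c>0$, and $H^*(M)$ has a basis
  $1,y,x,z,\omega$ in the degrees
  \[
    0,\quad a,\quad \mu,\quad \mu+c,\quad n,
  \]
  with $x^2=yz=\omega$. We first claim that
  \begin{equation}\label{eq:dichotomy}
    \Sq^cx\neq0\quad\text{implies}\quad a=c\ \text{ or }\ a=2c .
  \end{equation}
  Suppose that $\Sq^cx=z$ and $a\neq c$. Then $xy\in H^{\mu+a}(M)=0$, and
  the Cartan formula gives $0=\Sq^c(xy)=yz+x\,\Sq^cy$. Thus $\Sq^cy=x$,
  which forces $c<a$. Moreover $\Sq^{2c}(y^2)=x^2\neq0$, so $y^2$ is a
  nonzero class of degree strictly between $\mu$ and $n$. Hence
  $2a=\mu+c$, that is, $a=2c$. This proves \eqref{eq:dichotomy}.

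  Next we show that $\mu$ is a power of $2$. If it is not, then $\Sq^\mu$
  is decomposable, so $\Sq^cx\neq0$. There is no cohomology strictly
  between the degrees $\mu$ and $\mu+c$, so $c$ is a power of $2$. By
  \eqref{eq:dichotomy}, we must have $\mu=3c$. The Adem relation for
  $\Sq^c\Sq^{2c}$ expresses $\Sq^{3c}$ as $\Sq^c\Sq^{2c}$ plus a linear
  combination of the operations $\Sq^{3c-e}\Sq^e$ with $0<e\leq c/2$. All
  of these vanish on $x$ for degree reasons, contradicting $x^2\neq0$.

  Now assume that $\mu\geq16$. If $\Sq^cx\neq0$, then $a=c$ by
  \eqref{eq:dichotomy}. If $\Sq^cx=0$, then Theorem~\ref{theorem:adams}
  applies to $x$. It shows that $c=2^i+2^j-1$ for some $i\leq j$, and
  that a Steenrod operation of degree $a$ carries $z$ to $\omega$. As
  there is no cohomology in the degrees between those of $z$ and
  $\omega$, the number $a$ is a power of $2$. If $a>1$, then $c$ is even,
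  so $i=0$ and $c$ is also a power of $2$. Since $a+c$ is a power of $2$,
  this forces $a=c$. In all cases, either $a=c$ or $a=1$.

  The case $a=c$ is ruled out by Lemma~\ref{lemma:equally-spaced}.
  Suppose that $a=1$. Then $y^2=0$, and the total Wu class of $M$ is
  $1+w_1+x$. By Wu's formula, the bundle $\xi=\tau_M\oplus\det\tau_M$ has
  $w_e(\xi)=0$ for $0<e<\mu$, and $w_\mu(\xi)=x$. Its Thom class $u$
  therefore satisfies the hypothesis of Theorem~\ref{theorem:adams}, and
  $\Sq^\mu u=xu\neq0$. The only nonzero class of degree strictly between
  those of $u$ and $xu$ is $yu$, so $xu$ is obtained from $yu$ by a
  Steenrod operation. But $\Sq^e(yu)=(\Sq^ey)\,u=0$ for $0<e<\mu$. This
  contradiction shows that $\mu\in\{1,2,4,8\}$.
\end{proof}

\begin{remark}
  The list of dimensions grows at the next step, since $\RP^6$, $\CP^6$
  and $\HP^6$ have Morse functions with seven critical points. For
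  general odd $k$, we have not proved a linear bound in the nonorientable
  case. The argument of Section~\ref{section:denominators} takes place in
  rational cohomology, which vanishes in positive degrees for a manifold
  such as $\RP^6$.
\end{remark}

\appendix
\section{Estimating $p$-adic valuations}
\label{appendix:valuations}

Here we prove the three elementary estimates used above. As in
Section~\ref{section:fundamental-class}, $\ell=3$ if $p=2$, and $\ell$ is
a primitive root modulo $p^2$ otherwise.

\begin{lemma}\label{lemma:order}
  For every integer $i\geq1$,
  \[
    \nu_p(\ell^i-1)\leq2+\nu_p(i),\qquad \nu_p(\ell^{2i}-1)\leq3+\nu_p(i).
  \]
\end{lemma}

\begin{proof}
  The valuation $\nu_2(3^i-1)$ is $1$ for $i$ odd and $2+\nu_2(i)$ for
  $i$ even. For $p$ odd, $\ell$ is a primitive root modulo every power of
  $p$, so $\nu_p(\ell^i-1)$ is $1+\nu_p(i)$ if $p-1$ divides $i$, and is
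  $0$ otherwise. This gives the first inequality. The second follows by
  replacing $i$ with $2i$.
\end{proof}

\begin{lemma}\label{lemma:distinct}
  Let $A$ be a set of integers in the interval $[1,R]$. For every integer
  $h\geq0$,
  \[
    \sum_{u\in A}\nu_p(u)\leq h\,|A|+\frac{R}{p^h(p-1)} .
  \]
\end{lemma}

\begin{proof}
  The left side equals $\sum_{e\geq1}\#\{u\in A: p^e\mid u\}$. We bound
  the $e$-th summand by $|A|$ when $e\leq h$, and by $R/p^e$ when $e>h$.
\end{proof}

\begin{lemma}\label{lemma:factorial}
  For all integers $j\geq1$ and $h\geq0$,
  \[
    \nu_p\bigl((2j-1)!\bigr)\geq\frac{2j}{p-1}\Bigl(1-\frac1{p^h}\Bigr)-h-1 .
  \]
\end{lemma}

\begin{proof}
  Let $\wt_p(u)$ be the sum of the digits of $u$ in base $p$. The lowest
  $h$ digits contribute at most $(p-1)h$, and the others contribute at
  most $u/p^h$. By Legendre's formula,
  \[
    \nu_p(u!)=\frac{u-\wt_p(u)}{p-1}\geq\frac{u}{p-1}\Bigl(1-\frac1{p^h}\Bigr)-h .
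  \]
  Now take $u=2j-1$.
\end{proof}

\end{document}
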